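\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}
\newtheorem*{question*}{Question}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Zbar}{\overline{\ZZ}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\bfK}{\mathbf{K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Trd}{Trd}
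\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}

\title{On the common reductions of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the smooth projective varieties that can be reached from a Shimura variety by repeatedly reducing modulo a prime and lifting back to characteristic zero.
Let $X$ be a quaternionic Shimura variety of dimension $r$ over a totally real field $F$, with $3 \leq r < [F:\QQ]$.
We prove that every variety reached from $X$ through odd primes not dividing the level is again a Shimura variety, with the same data at the finite places.
Conversely, if the discriminant of $F$ is odd and prime to the level, then every permutation of the real places of $F$ is realized in this way, whether or not it is induced by the Galois group.

The second statement also holds for unitary Shimura varieties of any rank that are definite at some real place.
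As an application we obtain arbitrarily many pairwise non-conjugate Shimura varieties with one and the same smooth reduction.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The integral model of a Shimura variety at parahoric level is built from its generic fiber (\cite{kpz}).
It can be characterized by the display that it carries (\cite{pappas}), and by a theorem of Hoff its special fiber is smooth over a stack of truncated displays (\cite{hoff}).
In this article we go in the opposite direction and ask what the special fiber remembers about the generic fiber.

Let us make this precise for quaternionic Shimura varieties.
Let $F$ be a totally real field, let $B$ be a quaternion algebra over $F$ and let $\Sigma \neq \emptyset$ be the set of real places at which $B$ splits.
Write $\widehat{B} = B \otimes_{\QQ} \Af$ and let $K \subseteq \widehat{B}^1$ be a compact open subgroup of the group of elements of reduced norm $1$.
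We always assume that the image of $K$ in $B_{\lambda}^1$ is torsion-free for some finite place $\lambda$.
After choosing isomorphisms $B_{\tau} \cong M_2(\RR)$ for $\tau \in \Sigma$, which we drop from the notation, we obtain the smooth complex variety
\[
    X(B, K) = (B^1 \cap K) \backslash \HH^{\Sigma},
\]
where $\HH$ is the upper half plane.
It is projective if $B$ is a division algebra.

We call an integer $N$ a \emph{level} for $(B, K)$ if it is even and divisible by $\lambda$, and if for all $p \nmid N$ the algebra $B$ splits above $p$ and $K = K^p K_p$, where $K_p$ is the norm $1$ group of a maximal order.
The prime $p$ is allowed to ramify in $F$.
In that case $K_p$ is parahoric but not hyperspecial.

\begin{definition*}
Two smooth projective $\CC$-schemes $X$ and $Y$ have a \emph{common reduction at $p$} if there are field isomorphisms $\iota, \iota' \colon \CC \to \Qbar_p$ and smooth proper $\Zbar_p$-schemes with generic fibers $\iota X$ and $\iota' Y$ whose special fibers are isomorphic.
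They are \emph{linked away from $N$} if they are joined by a finite chain of common reductions at primes not dividing $N$.
\end{definition*}

\begin{question*}
Which varieties are linked to $X(B, K)$?
\end{question*}

Over $\CC$ a compact $X(B, K)$ of dimension at least $2$ has no deformations, so one might expect to meet only its conjugates under $\Aut(\CC)$.
Conjugation leaves the finite places alone and moves $\Sigma$ by an element of the Galois group.
We will see that the Galois group has to be replaced by the full symmetric group of the real places.

\begin{definition*}
A \emph{plectic conjugate} of $X(B, K)$ is a variety $X(B', K')$ of the same dimension, where $B'$ is a quaternion algebra over $F$ and some isomorphism $\widehat{B} \to \widehat{B}'$ of $F \otimes \Af$-algebras carries $K$ onto $K'$.
\end{definition*}

\medskip

The closest earlier work is the following.

\begin{itemize}
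    \item
    Rigidity over $\CC$ is due to Calabi and Vesentini (\cite{cv}) and, for quotients of polydiscs, to Matsushima and Shimura (\cite{ms}).
    Jost and Yau (\cite{jy}) and Mok (\cite{mok}) prove strong rigidity theorems for K\"ahler manifolds that are homotopy equivalent to such a quotient.
    These do not apply here, because a common reduction does not preserve the fundamental group, even up to commensurability.

    \item
    Pappas and Rapoport (\cite{pr}) introduce splitting models at primes that ramify in $F$, and Bijakowski and Hernandez (\cite{bh}) determine when they are smooth.
    We use these models and claim no novelty for their properties.

    \item
    Helm (\cite{helm}), Tian and Xiao (\cite{tx}) and Xiao and Zhu (\cite{xz}) relate the special fibers of different Shimura varieties by correspondences.
    Van den Hove (\cite{vdh}) constructs such correspondences for splitting models.
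    Proposition~\ref{prop:same-fiber} is an elementary case of this phenomenon in which the correspondence is an isomorphism.

    \item
    Nekov\'a\v{r} and Scholl (\cite{ns}) conjecture that the Galois symmetry of a Shimura variety attached to a group over $F$ extends to a plectic group that permutes the real places freely.
    Local versions on the level of cohomology are due to Li-Huerta and to Feng, Tamiozzo and Zhang, the latter using Igusa stacks (see \cite{dvhkz}).

    \item
    Corlette and Simpson (\cite{cs}) show that Zariski dense local systems of rank $2$ come from orbicurves or from polydisc Shimura varieties.
    Lemma~\ref{lem:arithmetic} follows their argument.
\end{itemize}

\subsection*{Content}

\subsubsection*{Permuting the real places}
Two real places of $F$ can become congruent modulo a ramified prime, and the special fiber of a splitting model cannot tell them apart.
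By Minkowski's theorem there are enough such congruences to generate all permutations.
This gives our first result.

\begin{theorem*}[Theorem~\ref{thm:unitary}]
Consider a unitary Shimura variety over $F$ that is definite at some real place, and assume that the primes ramified in $F$ are good for it (Definition~\ref{def:good}).
Then every permutation of its signatures among the real places is realized by a Hecke equivariant chain of common reductions.
\end{theorem*}

\subsubsection*{Rigidity in mixed characteristic}
The main work goes into the converse.
It concerns an arbitrary lift of the special fiber.
We do not assume that any abelian scheme, display or Hecke correspondence lifts along with it.

\begin{theorem*}[Theorem~\ref{thm:rigidity}]
Let $X = X(B, K)$ be of level $N$ and of dimension $r$ with $3 \leq r < [F:\QQ]$.
Every smooth projective variety that has a common reduction with $X$ at a prime $p \nmid N$ is a plectic conjugate of $X$.
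\end{theorem*}

To prove this we carry an $\ell$-adic local system across the common special fiber to the unknown variety $Y$.
It is rigid, so it comes from an abelian scheme over $Y$.
Comparing Frobenius traces on the special fiber recovers $F$ and the prime-to-$p$ part of $(B, K)$.
The cohomology ring then forces the period map of $Y$ to be finite and surjective, and a volume computation shows that it has degree $1$.

\subsubsection*{Applications}
Together the two results describe plectic conjugation without any reference to groups.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $X$ be as in the previous theorem and assume that $N$ is prime to the discriminant of $F$.
Then every variety linked to $X$ away from $N$ is a plectic conjugate of $X$, and every set of $r$ real places is the set of split places of such a variety.
\end{theorem*}

In particular Mostow rigidity fails modulo $p$.
For every odd $p$ and every $r \geq 2$ there are smooth projective varieties of dimension $r$ over $\overline{\mathbb{F}}_p$ that lift to arbitrarily many pairwise non-conjugate Shimura varieties (Corollary~\ref{cor:many}).

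These results fall short of the plectic conjecture.
We realize each permutation geometrically, but we do not construct an action of the plectic group.
We also leave rigidity open for surfaces, for primes dividing $N$ and for unitary groups of rank greater than $2$.

\subsection*{Notation}

\begin{itemize}
    \item
    We write $k$ for the residue field of $\Zbar_p$.
    Given $\iota \colon \CC \to \Qbar_p$, two complex embeddings of a number field are \emph{congruent} if they induce the same homomorphism from its ring of integers to $k$.

    \item
    We write $\Trd$ for the reduced trace of a quaternion algebra $B$ and $B^0$ for its kernel, on which $B^1$ acts by conjugation.
    The norm of a finite place $v$ is $q_v$.

    \item
    The canonical class of a smooth variety $Y$ is denoted by $\kappa_Y$.
\end{itemize}

\section{Splitting models} \label{sec:splitting}

In this section we recall the splitting models of unitary Shimura varieties and compare their special fibers for different signatures.

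\begin{notation}
Let $E$ be a totally imaginary quadratic extension of $F$.
Let $V$ be an $n$-dimensional $E$-vector space with a nondegenerate alternating form $\psi \colon V \times V \to \QQ$ satisfying $\psi(ax, y) = \psi(x, \bar{a} y)$.
Let $G$ be the $\QQ$-group of $E$-linear similitudes of $\psi$ and let $\bfK \subseteq G(\Af)$ be a small enough compact open subgroup.

A \emph{signature} is a function $s \colon \Hom(E, \CC) \to \{0, \dotsc, n\}$ with $s(\phi) + s(\bar{\phi}) = n$.
We only consider signatures that take the value $0$ somewhere.

We write $M_{\bfK}(s)$ for the moduli space over $\CC$ of tuples $(A, i, \mu, \eta)$ as in \cite[Section 5]{kottwitz}.
Here $A$ is an abelian scheme up to isogeny, $i$ is an action of $E$ such that $\phi$ has multiplicity $s(\phi)$ in $\operatorname{Lie} A$, $\mu$ is a homogeneous polarization that induces complex conjugation on $E$, and $\eta$ is a $\bfK$-level structure.
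This is a finite disjoint union of Shimura varieties for unitary similitude groups that have signature $s$ and agree with $G$ over $\Af$, see \cite[Section 8]{kottwitz}.
\end{notation}

\subsection{The moduli problem}

\begin{definition} \label{def:good}
A prime $p$ is \emph{good} if the following conditions hold.
\begin{itemize}
    \item The primes of $F$ above $p$ are unramified in $E$.
    \item We have $\bfK = \bfK^p \bfK_p$, where $\bfK_p$ is the stabilizer of a self-dual $\calO_E \otimes \ZZ_p$-lattice in $V \otimes \QQ_p$.
    \item Tuples $(A, i, \mu)$ up to prime-to-$p$ isogeny with a $\bfK^p$-level structure have no nontrivial automorphisms.
\end{itemize}
\end{definition}

Fix a good prime $p$ and an isomorphism $\iota \colon \CC \to \Qbar_p$.
Let $\calO$ be the ring of integers of a finite extension of $\QQ_p$ that contains all conjugates of $E$.
Since $E/F$ is unramified above $p$, complex conjugation acts freely on the set of congruence classes in $\Hom(E, \CC)$.
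For the same reason each class restricts bijectively to a congruence class in $\Hom(F, \CC)$.

Choose a set $\mathcal{B}$ of representatives for the congruence classes modulo conjugation, and choose an ordering $\phi_{\beta, 1}, \dotsc, \phi_{\beta, e_{\beta}}$ of each $\beta \in \mathcal{B}$.
The ring $\calO_E \otimes \calO$ is a product of local rings indexed by the congruence classes.
The factor at $\beta$ is
\[
    \calO[T] \Big/ \prod_{j = 1}^{e_{\beta}} (T - \pi_{\beta, j}),
\]
where $T$ is a uniformizer of the corresponding prime of $E$ and $\pi_{\beta, j} = \iota\phi_{\beta, j}(T)$.

\begin{definition}[Pappas--Rapoport]
The \emph{splitting model} $\mathcal{M}_{\bfK}(s)$ is the $\calO$-scheme classifying the following data.
\begin{itemize}
    \item
    An abelian scheme $A$ of dimension $n[F:\QQ]$ up to prime-to-$p$ isogeny, with an action of $\calO_E$, a homogeneous prime-to-$p$ polarization inducing complex conjugation on $\calO_E$, and a $\bfK^p$-level structure.

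    \item
    For each $\beta \in \mathcal{B}$ a filtration $0 = \mathcal{F}_{\beta, 0} \subseteq \dotsb \subseteq \mathcal{F}_{\beta, e_{\beta}} = \omega_{A, \beta}$ of the $\beta$-part of the Hodge bundle, such that $\mathcal{F}_{\beta, j}/\mathcal{F}_{\beta, j - 1}$ is locally free of rank $s(\phi_{\beta, j})$ and $(T - \pi_{\beta, j}) \mathcal{F}_{\beta, j} \subseteq \mathcal{F}_{\beta, j - 1}$.
\end{itemize}
\end{definition}

\begin{proposition} \label{prop:smooth-proper}
The scheme $\mathcal{M}_{\bfK}(s)$ is smooth and proper over $\calO$, and its geometric generic fiber is $\iota M_{\bfK}(s)$.
\end{proposition}

\begin{proof}
We recall the argument, see also \cite{pr} and \cite{bh}.
In characteristic $0$ the filtrations are sums of eigenspaces.
So they are unique, and they exist precisely if the signature is $s$.
Moreover all self-dual lattices of rank $n$ are isometric, because $E/F$ is unramified above $p$.
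This identifies the generic fiber.

Let $R' \to R$ be a square zero extension of Artinian local $\calO$-algebras with perfect residue field of characteristic $p$, and consider an $R$-point.
The value $H$ at $R'$ of the Dieudonn\'e crystal of $A$ is free of rank $n$ over $\calO_E \otimes R'$.
The polarization puts $H_{\beta}$ and $H_{\bar{\beta}}$ in perfect duality.
By Grothendieck--Messing theory, lifting the point therefore amounts to lifting the flags $\mathcal{F}_{\beta, \bullet}$ to $H_{\beta}$ for $\beta \in \mathcal{B}$.
Once $\mathcal{F}_{\beta, j - 1}$ is lifted, the module $(T - \pi_{\beta, j})^{-1} \mathcal{F}_{\beta, j - 1} / \mathcal{F}_{\beta, j - 1}$ is free of rank $n$ over $R'$, and $\mathcal{F}_{\beta, j}$ corresponds to an arbitrary direct summand of rank $s(\phi_{\beta, j})$ in it (\cite[Section 5]{pr}).
Direct summands can be lifted, so the scheme is smooth.

By flatness it suffices to check the valuative criterion for complete discrete valuation rings of mixed characteristic.
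After a finite extension $A$ has semistable reduction.
If the torus in its Raynaud extension were nontrivial, its rational character group would be a nonzero $E$-vector space.
Then every embedding of $E$ would occur in $\operatorname{Lie} A$, which is impossible since $s$ takes the value $0$.
So $A$ has good reduction and all the data extend.
\end{proof}

\subsection{Permuting the signatures}

\begin{proposition} \label{prop:same-fiber}
Let $w$ be a permutation of $\Hom(F, \CC)$ that preserves each congruence class.
Let $\tilde{w}$ be its unique lift to $\Hom(E, \CC)$ that preserves each congruence class.
Then, for suitable orderings, the special fibers of $\mathcal{M}_{\bfK}(s)$ and $\mathcal{M}_{\bfK}(s \circ \tilde{w}^{-1})$ are isomorphic, compatibly with the action of $G(\Af^p)$ for varying $\bfK^p$.
\end{proposition}

\begin{proof}
The permutation $\tilde{w}$ commutes with complex conjugation by uniqueness, so $s \circ \tilde{w}^{-1}$ is a signature.
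Use any orderings $(\phi_{\beta, j})_j$ for $s$ and the orderings $(\tilde{w} \phi_{\beta, j})_j$ for $s \circ \tilde{w}^{-1}$.
The prescribed ranks are then the same, and all $\pi_{\beta, j}$ vanish in $k$.
So the two moduli problems coincide on $k$-schemes.
\end{proof}

\begin{lemma} \label{lem:minkowski}
Call two distinct embeddings in $\Hom(F, \CC)$ adjacent if they are congruent for some $p$ and $\iota$; such a prime $p$ ramifies in $F$.
Then the transpositions of adjacent embeddings generate the symmetric group of $\Hom(F, \CC)$.
\end{lemma}

\begin{proof}
We have to show that the adjacency graph is connected.
Let $\widetilde{F} \subseteq \CC$ be the Galois closure of $F$.
An element of an inertia subgroup of $\operatorname{Gal}(\widetilde{F}/\QQ)$ sends each embedding to a congruent one, so it preserves each connected component.
By Minkowski's theorem the inertia subgroups generate $\operatorname{Gal}(\widetilde{F}/\QQ)$, and this group acts transitively on the vertices.
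\end{proof}

\begin{theorem} \label{thm:unitary}
Assume that all primes dividing the discriminant $d_F$ of $F$ are good.
Then every permutation of $\Hom(F, \CC)$ has a lift $\tilde{w}$ to $\Hom(E, \CC)$ such that $M_{\bfK}(s)$ and $M_{\bfK}(s \circ \tilde{w}^{-1})$ are joined by a chain of common reductions at primes dividing $d_F$.
The chain is compatible with the Hecke correspondences away from $d_F$.

In particular, for $\ell \nmid d_F$ there is an isomorphism of rings
\[
    H^{\ast}\big(M_{\bfK}(s), \ZZ_{\ell}\big) \cong H^{\ast}\big(M_{\bfK}(s \circ \tilde{w}^{-1}), \ZZ_{\ell}\big)
\]
that commutes with these Hecke correspondences.
\end{theorem}

\begin{proof}
Write the permutation as a product of transpositions as in Lemma~\ref{lem:minkowski}, and apply Propositions~\ref{prop:smooth-proper} and~\ref{prop:same-fiber} to each of them.
The last statement follows by smooth and proper base change.
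\end{proof}

\section{Quaternionic Shimura varieties} \label{sec:quaternionic}

We first realize $X(B, K)$ as a component of a unitary Shimura variety.
Then we study an arbitrary variety that has a common reduction with it.

\begin{notation}
Let $X = X(B, K)$ and $r = \lvert \Sigma \rvert$.
For $\tau \in \Sigma$ we write $x_{\tau} \in H^2(X, \RR)$ for the class of the invariant area form on the $\tau$-th factor of $\HH^{\Sigma}$, normalized so that $\kappa_X = \sum_{\tau} x_{\tau}$.
We have $x_{\tau}^2 = 0$.
If $X$ is compact, then the products $\prod_{\tau \in I} x_{\tau}$ for $I \subseteq \Sigma$ are linearly independent.
\end{notation}

We will use the following two classical results.

\begin{theorem}[Matsushima--Shimura, \cite{ms}] \label{thm:ms}
Let $X$ be compact and let $i \neq r$.
Then $H^i(X, \CC)$ is spanned by products of the $x_{\tau}$, and $H^i(X, B^0) = 0$.
\end{theorem}

The Euler characteristic of $X$ is nonzero, so it follows that $H^r(X, B^0) \neq 0$.

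\begin{theorem}[Shimizu, see {\cite[Chapter 39]{voight}}] \label{thm:volume}
Let $X$ be compact and let $\calO_B$ be a maximal order with $K \subseteq \widehat{\calO}_B^1$.
Then
\[
    \kappa_X^r = c \cdot \big[\widehat{\calO}_B^1 : K\big] \cdot \prod_v (q_v - 1),
\]
where $v$ runs over the finite places at which $B$ ramifies and $c > 0$ depends only on $F$ and $r$.
\end{theorem}

\subsection{Comparison to unitary Shimura varieties}

\begin{construction} \label{con:hodge}
Let $E \subseteq B$ be a totally imaginary quadratic extension of $F$ and view $V = B$ as a left $E$-vector space.
Let $h$ be the Hermitian form on $V$ for which $h(x, x)$ is the reduced norm of $x$.
The action $x \mapsto x b^{-1}$ identifies $B^1$ with $\SU(h)$, and the $E$-linear trace of $b \in B^1$ is $\Trd(b)$.

Set $\psi = \operatorname{Tr}_{E/\QQ}(\delta h)$ for some $\delta \in E^{\times}$ with $\bar{\delta} = -\delta$, and consider the $E$-linear complex structures on $V \otimes_{F, \tau} \RR$ that are polarized by $\psi$.
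For $\tau \notin \Sigma$ there is exactly one.
For $\tau \in \Sigma$ they form the disc of $h$-negative lines or the disc of $h$-positive lines, depending on the sign of $\delta$ at $\tau$.
These two discs are the upper and the lower half plane.
So we can choose $\delta$ in such a way that we get a $B^1$-equivariant polarized variation of Hodge structure of type $\{(-1, 0), (0, -1)\}$ on $\HH^{\Sigma}$, with fiber $V$ and with an action of $E$.
Its signature satisfies $s(\phi) = 1$ if and only if $\phi$ lies above $\Sigma$.
\end{construction}

\begin{lemma} \label{lem:component}
Assume that $r < [F:\QQ]$, let $N$ be a level for $(B, K)$ and let $p \nmid N$.
Then $E$, $\psi$ and $\bfK$ can be chosen such that the following statements hold.
\begin{enumerate}
    \item The prime $p$ is good and $X$ is a connected component of $M_{\bfK}(s)$.
    \item Let $s'$ be a signature that takes the value $1$ precisely above a set $\Sigma'$ of $r$ real places. Then every component of $M_{\bfK}(s')$ is a plectic conjugate of $X$ with set of split places $\Sigma'$.
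\end{enumerate}
\end{lemma}

\begin{proof}
As $B$ splits above $p$, we can choose $E \subseteq B$ such that all places $v \mid p$ of $F$ split in $E$.
Then $V_v = V_1 \oplus V_2$, where $V_1$ and $V_2$ are standard representations of $B_v^1 \cong \SL_2(F_v)$ that are in duality under $\psi$.
The sum of a $K_v$-stable lattice in $V_1$ and its dual in $V_2$ is self-dual and has stabilizer $K_v$ in $B_v^1$.
These lattices define $\bfK_p$.

Away from $p$ choose a $K^p$-stable $\calO_E$-lattice, and let $U \subseteq G(\Af^p)$ be its principal congruence subgroup of level $m \geq 3$.
Take $m$ so divisible that $U \cap \widehat{B}^1 \subseteq K^p$, and set $\bfK^p = K^p U$.
Then $\bfK \cap \widehat{B}^1 = K$, and $1$ is the only root of unity in $E \cap \det(\bfK^p)$.

An automorphism of a tuple with $\bfK^p$-level structure has finite order, so it has multiplier and determinant $1$.
Its component at $\lambda$ is thus a torsion element in the image of $K$, hence trivial.
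The characteristic polynomial over $E$ does not depend on the place, so the automorphism is trivial.
Therefore $p$ is good.

Now let $(A, i, \mu, \eta)$ be a point of $M_{\bfK}(s')$ and set $V' = H_1(A, \QQ)$.
The $F$-span of $\SU(V')$ is a quaternion algebra $B'$ whose set of split real places is $\Sigma'$.
A representative of $\eta$ gives an isomorphism $\widehat{B} \to \widehat{B}'$, and we let $K'$ be the image of $K$.
The component through our point is the quotient of $\HH^{\Sigma'}$ by the group of similitudes of $V'$ that have positive multiplier and preserve $\eta$.
Such a similitude has multiplier $1$.
Its determinant is a unit of absolute value $1$ everywhere, hence a root of unity, hence equal to $1$.
So the component is $X(B', K')$.
This proves (2), and taking $V' = V$ proves (1).
\end{proof}

\begin{proposition} \label{prop:existence}
Assume that $r < [F:\QQ]$ and $p \nmid N$, and fix $\iota$.
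Then $\iota X$ has a smooth proper model $\mathcal{X}$ with the following property.
For every permutation $w$ of the real places that preserves each congruence class, the special fiber of $\mathcal{X}$ is also the reduction of a plectic conjugate of $X$ with set of split places $w \Sigma$.
\end{proposition}

\begin{proof}
The connected components of a smooth proper $\Zbar_p$-scheme correspond bijectively to those of either fiber.
Let $\mathcal{X}$ be the component of the splitting model that corresponds to $X$ under Lemma~\ref{lem:component}, and apply Proposition~\ref{prop:same-fiber}.
\end{proof}

\subsection{Crossing the special fiber}

\begin{notation} \label{not:rigidity}
Until the end of Subsection~\ref{subsec:period} we assume that $3 \leq r < [F:\QQ]$, and that $Y$ has a common reduction with $X$ at a prime $p \nmid N$.
Note that $Y$ is connected of dimension $r$.
The residue characteristic $\ell$ of $\lambda$ is different from $p$.

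Let $\mathcal{X}_1$ and $\mathcal{Y}$ be the given models of $\iota X$ and $\iota' Y$, and let $Z$ be their common special fiber.
Let $\mathcal{X}$ be the model from Proposition~\ref{prop:existence} and let $A$ be the universal abelian scheme over it.
We descend all of these to the ring of integers of a finite extension $\mathcal{K}$ of $\QQ_p$, which we enlarge when necessary.
In particular $Z$ is now a variety over a finite field.
We write $\Pi$ for the topological fundamental group of $Y$.
\end{notation}

\begin{lemma} \label{lem:transport}
The abelian scheme $A$ extends over the generic point of $Z \subseteq \mathcal{X}_1$.
Its prime-to-$p$ monodromy gives rise to a homomorphism
\[
    \rho = (\rho_v)_{v \nmid p} \colon \Pi \to K^p
\]
with dense image.
Moreover the following statements hold.
\begin{enumerate}
    \item There is an isomorphism of graded rings $H^{\ast}(Y, \CC) \cong H^{\ast}(X, \CC)$. In particular $H^1(Y, \CC) = 0$.
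    \item We have $H^i(Y, B_{\lambda}^0) = 0$ for $i \neq r$, where $\Pi$ acts through $\rho_{\lambda}$.
    \item We have $\kappa_Y^r = \kappa_X^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue as Matsusaka and Mumford do in \cite{mm}.
By semicontinuity the special fiber of $\mathcal{X}$ has a nonzero pluricanonical form, so it is not ruled.
By a theorem of Abhyankar (see \cite[Theorem VI.1.2]{kollar}), an exceptional divisor over a regular excellent scheme is ruled.
So the valuation defined by the special fiber of $\mathcal{X}$ has a divisor as its center on $\mathcal{X}_1$, and this divisor can only be $Z$.
Thus $\mathcal{X}$ and $\mathcal{X}_1$ agree near the generic points of their special fibers, which gives the first claim.

By purity of the branch locus the prime-to-$p$ Tate modules of $A$ extend to local systems on $\mathcal{X}_1$.
So the geometric monodromy representation of $X$ factors through the \'etale fundamental group of $Z_k$.
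Its image is $K^p$ by strong approximation.
We define $\rho$ by composing with the specialization map for $\mathcal{Y}$, which has dense image.

Statements (1) and (2) follow from Theorem~\ref{thm:ms} and smooth and proper base change for $\mathcal{X}_1$ and $\mathcal{Y}$, after choosing an embedding $\QQ_{\ell} \to \CC$.
In (3) both sides are equal to $\kappa_Z^r$.
\end{proof}

\subsection{Recovering the quaternion algebra}

Set $\Delta = \rho_{\lambda}(\Pi) \subseteq B_{\lambda}^1$.
This group is torsion-free, and it is dense in an open subgroup of $B_{\lambda}^1$.
Let $L \subseteq F_{\lambda}$ be the field generated by $\Trd(\Delta)$ and let $B' \subseteq B_{\lambda}$ be the $L$-span of $\Delta$.
As $\Delta$ is absolutely irreducible, $B'$ is a quaternion algebra over $L$.

We need the following theorem.

\begin{theorem}[Simpson, Esnault--Groechenig] \label{thm:rigid}
Let $\mathbb{V}$ be an irreducible complex local system with trivial determinant on a smooth projective variety, and assume that $H^1(\operatorname{End}^0 \mathbb{V}) = 0$.
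Then $\mathbb{V}$ underlies a polarized complex variation of Hodge structure, and the traces of its monodromy are algebraic integers.
\end{theorem}

\begin{proof}
See \cite[Lemma 4.5]{simpson} and \cite[Theorem 1.1]{eg}.
\end{proof}

\begin{lemma} \label{lem:arithmetic}
The field $L$ is a totally real number field and $\Delta$ lies in a maximal order $\calO'$ of $B'$.
The set $\Sigma'$ of real places at which $B'$ splits is not empty.
For $\sigma \in \Sigma'$ and a suitable isomorphism $B'_{\sigma} \cong M_2(\RR)$ there is a nonconstant $\Pi$-equivariant holomorphic map
\[
    f_{\sigma} \colon \widetilde{Y} \to \HH
\]
on the universal cover of $Y$.
\end{lemma}

\begin{proof}
Every embedding $\sigma \colon L \to \CC$ extends to $F_{\lambda}$.
By Lemma~\ref{lem:transport}(2), Theorem~\ref{thm:rigid} applies to the resulting representation $\Pi \to \SL_2(\CC)$.
Since $\Pi$ is finitely generated, $L$ is a number field and $\calO_L[\Delta]$ is an order.

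There are two possibilities for an irreducible variation of rank $2$.
Either it has a single Hodge type and its monodromy lies in $\SU(2)$.
Or it has two Hodge types, its monodromy lies in $\SU(1, 1) \cong \SL_2(\RR)$, and its period map is a nonconstant equivariant holomorphic map to $\HH$.
In both cases the traces are real, and $B'_{\sigma}$ splits precisely in the second case.
This case occurs for some $\sigma$, because otherwise $\calO'^1$ would be finite.
\end{proof}

We now apply Construction~\ref{con:hodge} to $B'$ and some $E' \subseteq B'$, choose a lattice that is stable under $\calO_{E'}$ and $\Delta$, and pull back along $(f_{\sigma})_{\sigma}$.
This gives an abelian scheme $A'$ over $Y$ with an action of $\calO_{E'}$.
Using $\iota'$ we may assume that $A'$ is defined over the generic fiber $Y_{\mathcal{K}}$ of $\mathcal{Y}$.

\begin{proposition} \label{prop:same-algebra}
We have $L = F$ inside $F_{\lambda}$.
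There is an isomorphism $B \otimes \Af^p \to B' \otimes \Af^p$ of $F \otimes \Af^p$-algebras that sends $\rho(\gamma)$ to the element $\rho_{\lambda}(\gamma) \in B'$ for all $\gamma \in \Pi$.
\end{proposition}

\begin{proof}
Let $\Qbar$ be the algebraic closure of $\QQ$ in an algebraic closure $\Qbar_{\ell}$ of $F_{\lambda}$, and call the inclusion $j_0$.
The field $\Qbar$ contains $F$ and $L$, and we extend these inclusions to $E$ and $E'$.
For a prime $\ell' \neq p$ and an embedding $j \colon \Qbar \to \Qbar_{\ell'}$ we write $V_j A$ and $V_j A'$ for the $j$-components of the rational $\ell'$-adic Tate modules.
They have rank $2$.
By the proof of Lemma~\ref{lem:transport} we may view $V_j A$ as a representation of $\pi_1(Z) = \pi_1(\mathcal{Y})$, and hence of $\pi_1(Y_{\mathcal{K}})$.

We first show that $A'$ has good reduction at the generic point of $Z$.
The representations $V_{j_0} A$ and $V_{j_0} A'$ are irreducible and isomorphic on $\Pi$.
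By Schur's lemma we get
\[
    V_{j_0} A' \cong V_{j_0} A \otimes \chi
\]
for a continuous $\ell$-adic character $\chi$ of the Galois group of $\mathcal{K}$.
As $\ell \neq p$, local class field theory shows that $\chi$ has finite order on inertia.
So we may assume that $\chi$ is unramified, and we let $c$ be its value at Frobenius.
Then $V_{j_0} A'$ is unramified at the generic point of $Z$.

The inertia invariants in $V_{\ell} A'$ form the rational Tate module of the special fiber of the N\'eron model (\cite[Section 1]{st}).
This module is free over $E' \otimes \QQ_{\ell}$, because the same is true for the Tate module of a torus or an abelian variety with an action of $\calO_{E'}$.
Its rank is $2$ at $j_0$, so it is all of $V_{\ell} A'$.
The criterion of N\'eron--Ogg--Shafarevich now gives good reduction.
By purity, all $V_j A'$ are representations of $\pi_1(\mathcal{Y})$.

Let $U \subseteq Z$ be a dense open subset over which both $A$ and $A'$ induce abelian schemes, and let $x \in U$ be a closed point.
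The trace and the determinant of the Frobenius at $x$ on $V_j A$ are $j(a_x)$ and $j(d_x)$, for elements $a_x, d_x \in E$ that do not depend on $j$ (\cite[Section 2.1]{ribet}).
In the same way we get $a'_x, d'_x \in E'$.
Taking $j = j_0$ we find
\[
    a'_x = c^{\deg x} a_x \quad \text{and} \quad d'_x = c^{2 \deg x} d_x.
\]
So $c$ is algebraic and a unit away from $p$.
By Chebotarev's theorem, for every $j$ the character of $V_j A'$ is that of the twist of $V_j A$ by $j(c)^{\deg}$.
Restricting to $\Pi$ we obtain
\begin{equation} \label{eq:traces}
    j\big(\Trd \rho_{\lambda}(\gamma)\big) = j_v\big(\Trd \rho_v(\gamma)\big) \qquad \text{for all } \gamma \in \Pi.
\end{equation}
Here $v$ is the place of $F$ defined by $j$, and $j_v$ is the continuous extension of $j|_F$ to $F_v$.

The right hand side of \eqref{eq:traces} depends only on $j|_F$.
This shows that $L \subseteq F$.
On the other hand $\rho(\Pi)$ is dense in $K^p$, so distinct embeddings $F \to \Qbar_{\ell'}$ give distinct functions of $\gamma$ on the right.
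Since the left hand side depends only on $j|_L$, we conclude that $L = F$.

Now \eqref{eq:traces} says that the two surjections from $F_v[\Pi]$ to $B_v$ and to $B'_v$ induce the same trace form.
The kernel of each is the radical of this form.
So we obtain isomorphisms $B_v \to B'_v$ that are compatible with the maps from $\Pi$.
For almost all $v$ the images of $\Pi$ span the standard maximal orders on both sides, so these isomorphisms combine to an adelic one.
\end{proof}

\subsection{The period map} \label{subsec:period}

We use Proposition~\ref{prop:same-algebra} to view $K^p$ as a subgroup of $(B' \otimes \Af^p)^1$, and we set
\[
    K' = K^p \cdot (\calO' \otimes \ZZ_p)^1 \quad \text{and} \quad X' = X(B', K').
\]
Then $\Delta \subseteq K'$, so the maps $f_{\sigma}$ define a holomorphic map
\[
    \varphi \colon Y \to X'.
\]
The group $\Delta$ is dense in $K^p$, and is therefore Zariski dense in $\operatorname{Res}_{F/\QQ} B'^1$.

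\begin{lemma} \label{lem:independent}
For distinct $\sigma, \sigma' \in \Sigma'$ the form $df_{\sigma} \wedge df_{\sigma'}$ is not identically zero.
\end{lemma}

\begin{proof}
Write $f = f_{\sigma}$, and let $\mathcal{L}$ be the field of meromorphic functions $u$ on $\widetilde{Y}$ with $du \wedge df = 0$.
This field is stable under $\Pi$ and under the derivation $u \mapsto u' = du/df$.

We claim that $\mathcal{L}^{\Pi} = \CC$.
A nonconstant invariant would be a rational function on $Y$.
Resolve its indeterminacy, which does not change $\Pi$, and take the Stein factorization.
As $H^1(Y, \CC) = 0$, we get a morphism to $\mathbb{P}^1$ with connected fibers.
The fundamental group of a general fiber maps onto a normal subgroup $\Pi_0 \subseteq \Pi$.
The quotient $\Pi/\Pi_0$ is the orbifold fundamental group of the base, so it is generated by elements of finite order.

The map $f$ is locally constant along the fibers, so $\Pi_0$ fixes a point of $\HH$.
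If $\Pi_0$ acted nontrivially, this fixed point would be unique and hence fixed by $\Delta$, contrary to Zariski density.
Since $\Delta$ is torsion-free, it follows that $\rho_{\lambda}$ is trivial on $\Pi_0$, and then on $\Pi$.
This contradiction proves the claim.

Now suppose that $g = f_{\sigma'}$ lies in $\mathcal{L}$, and let $S \in \mathcal{L}$ be the Schwarzian derivative of $g$ with respect to $f$.
If $S = 0$, then $g$ is a M\"obius transformation of $f$.
The projective representations of $\Delta$ at $\sigma$ and $\sigma'$ are then conjugate, which again contradicts Zariski density.
So $S \neq 0$.

The differential $S \, df^2$ is $\Pi$-invariant, that is, $S$ has weight $4$.
Locally on a dense open subset put $u = S^{-1/4}$.
Up to fourth roots of unity $u$ has weight $-1$, and therefore $u''$ has weight $3$.
Thus
\[
    u^3 u'' = \frac{5 S'^2 - 4 S S''}{16 S^3}
\]
lies in $\mathcal{L}^{\Pi}$ and is equal to a constant $b$.
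It follows that
\[
    (u^2)''' = 2 u u''' + 6 u' u'' = -6 b u^{-3} u' + 6 b u^{-3} u' = 0.
\]
Hence $1/S = u^4 = P(f)$ for a nonzero polynomial $P$ of degree at most $4$, first locally and then everywhere.
As $1/S$ has weight $-4$, the polynomial $P$ is a $\Delta$-invariant vector in $\operatorname{Sym}^4 \CC^2$.
This is impossible.
\end{proof}

\begin{proposition} \label{prop:finite}
The variety $X'$ is compact of dimension $r$, and $\varphi$ is finite and surjective.
Moreover
\[
    \kappa_Y^r \geq \deg(\varphi) \cdot \kappa_{X'}^r.
\]
\end{proposition}

\begin{proof}
For $\sigma \in \Sigma'$ let $y_{\sigma} \in H^2(Y, \RR)$ be the pullback of the class $x_{\sigma}$ on $X'$.
It is represented by a nonzero semipositive $(1, 1)$-form, so it is nonzero, and we have $y_{\sigma}^2 = 0$.
For $\sigma \neq \sigma'$ the product $y_{\sigma} y_{\sigma'}$ is represented by a semipositive form that is nonzero by Lemma~\ref{lem:independent}.
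So $y_{\sigma} y_{\sigma'} \neq 0$.

Because $r \geq 3$, the classes $x_{\tau}$ with $\tau \in \Sigma$ form a basis of $H^2(X, \CC)$.
The only elements of square zero in this space are the multiples of a single $x_{\tau}$.
Under the ring isomorphism of Lemma~\ref{lem:transport}(1), the $y_{\sigma}$ thus correspond to nonzero multiples of pairwise distinct $x_{\tau}$.
In particular
\[
    \prod_{\sigma \in \Sigma'} y_{\sigma} \neq 0.
\]
So $\varphi$ is generically submersive.
As $Y$ is compact, $\varphi$ is surjective and $X'$ is compact.

Put $r' = \dim X'$.
Pullback along a surjective morphism of smooth projective varieties is injective on cohomology with coefficients in a local system of characteristic $0$.
So we have
\[
    0 \neq H^{r'}(X', B'^0) \otimes_F F_{\lambda} \subseteq H^{r'}(Y, B_{\lambda}^0),
\]
and Lemma~\ref{lem:transport}(2) gives $r' = r$.
The $y_{\sigma}$ then form a basis of $H^2(Y, \RR)$.
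Hence $\varphi$ contracts no curve, so it is finite.

Write the class of the ramification divisor as $\kappa_Y - \varphi^{\ast} \kappa_{X'} = \sum_{\sigma} a_{\sigma} y_{\sigma}$.
This divisor is effective and the $y_{\sigma}$ are nef, so intersecting with $\prod_{\sigma' \neq \sigma} y_{\sigma'}$ shows that $a_{\sigma} \geq 0$.
The inequality now follows from
\[
    \kappa_Y^r = \prod_{\sigma} (1 + a_{\sigma}) \cdot \deg(\varphi) \cdot \kappa_{X'}^r. \qedhere
\]
\end{proof}

\begin{theorem} \label{thm:rigidity}
Let $X = X(B, K)$ be of level $N$ and of dimension $r$ with $3 \leq r < [F:\QQ]$.
Let $Y$ be a smooth projective variety that has a common reduction with $X$ at a prime $p \nmid N$.
Then $Y$ is isomorphic to a plectic conjugate of $X$.
\end{theorem}

\begin{proof}
The data $(B, K)$ and $(B', K')$ agree at the finite places away from $p$.
At $p$ both groups come from maximal orders, and $B$ is split.
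Let $T$ be the set of places above $p$ at which $B'$ ramifies.
By Lemma~\ref{lem:transport}(3), Proposition~\ref{prop:finite} and Theorem~\ref{thm:volume} we have
\[
    \kappa_X^r = \kappa_Y^r \geq \deg(\varphi) \cdot \kappa_{X'}^r = \deg(\varphi) \cdot \prod_{v \in T} (q_v - 1) \cdot \kappa_X^r.
\]
Since $p$ is odd, this forces $T = \emptyset$ and $\deg(\varphi) = 1$.
So $\varphi$ is a finite birational morphism onto a smooth variety, hence an isomorphism.
Finally, the isomorphism of Proposition~\ref{prop:same-algebra} extends to an isomorphism $\widehat{B} \to \widehat{B}'$ that matches the maximal orders at $p$, and this carries $K$ onto $K'$.
\end{proof}

\subsection{Application to plectic conjugates}

\begin{theorem} \label{thm:main}
Let $X = X(B, K)$ be of level $N$ and of dimension $r$ with $3 \leq r < [F:\QQ]$.
\begin{enumerate}
    \item Every smooth projective variety that is linked to $X$ away from $N$ is a plectic conjugate of $X$.
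    \item Assume that $N$ is prime to $d_F$. Then for every set $\Sigma'$ of $r$ real places, $X$ is linked away from $N$ to a plectic conjugate whose set of split places is $\Sigma'$.
\end{enumerate}
\end{theorem}

\begin{proof}
A plectic conjugate of $X$ again has level $N$ and dimension $r$.
So (1) follows from Theorem~\ref{thm:rigidity} by induction on the length of the chain.

For (2) choose a permutation that takes $\Sigma$ to $\Sigma'$ and write it as a product of transpositions as in Lemma~\ref{lem:minkowski}.
The primes that occur divide $d_F$, so they do not divide $N$.
We conclude by applying Proposition~\ref{prop:existence} once for each transposition.
\end{proof}

\begin{corollary} \label{cor:many}
Let $p$ be an odd prime, let $r \geq 2$ and let $m \geq 1$.
Then there is a smooth projective variety of dimension $r$ over $\overline{\mathbb{F}}_p$ that is the reduction of $m$ quaternionic Shimura varieties, no two of which are conjugate under $\Aut(\CC)$ or have commensurable fundamental groups.
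\end{corollary}

\begin{proof}
Let $F$ be the maximal real subfield of $\QQ(\zeta_{p^a})$, with $a$ so large that its degree $d$ satisfies $d > r$ and $\binom{d}{r} \geq md$.
Let $B$ be split at exactly $r$ real places and at the place above $p$, and choose $K$ of level prime to $p$.
As $p$ is totally ramified in $F$, all real places are congruent.
By Proposition~\ref{prop:existence} the reduction of $X(B, K)$ lifts to a plectic conjugate with any prescribed set $\Sigma'$ of $r$ split places.

Conjugation by an automorphism of $\CC$ translates the signature of $M_{\bfK}(s)$, so by Lemma~\ref{lem:component} it translates $\Sigma'$ by an element of $\operatorname{Gal}(F/\QQ)$.
By Mostow--Margulis rigidity the commensurability class of the fundamental group determines the pair $(F, B')$ up to isomorphism, and hence determines $\Sigma'$ up to such a translation.
There are at least $\binom{d}{r}/d \geq m$ translation classes of sets $\Sigma'$.
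\end{proof}

\begin{remark}
For a concrete example take $F = \QQ(\zeta_{11} + \zeta_{11}^{-1})$ and arrange its five real places in a pentagon on which the Galois group acts by rotations.
Let $B$ be ramified exactly at two adjacent vertices and let $B'$ be ramified exactly at two non-adjacent vertices.
No Shimura threefold attached to $B$ is conjugate to one attached to $B'$.
Nevertheless, each $X(B, K)$ of level prime to $11$ has the same reduction modulo $11$ as some $X(B', K')$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bh} S. Bijakowski and V. Hernandez, \emph{On the geometry of the Pappas--Rapoport models for PEL Shimura varieties}, J. Inst. Math. Jussieu 22 (2023).

\bibitem{cv} E. Calabi and E. Vesentini, \emph{On compact, locally symmetric K\"ahler manifolds}, Ann. of Math. 71 (1960).

\bibitem{cs} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

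\bibitem{dvhkz} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, preprint, 2024.

\bibitem{eg} H. Esnault and M. Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).

\bibitem{helm} D. Helm, \emph{Towards a geometric Jacquet--Langlands correspondence for unitary Shimura varieties}, Duke Math. J. 155 (2010).

\bibitem{hoff} M. Hoff, \emph{On parahoric $(\mathcal{G}, \mu)$-displays}, preprint, 2023.

\bibitem{vdh} T. van den Hove, \emph{Cycles on splitting models of Shimura varieties}, arXiv:2603.08870.

\bibitem{jy} J. Jost and S.-T. Yau, \emph{A strong rigidity theorem for a certain class of compact complex analytic surfaces}, Math. Ann. 271 (1985).

\bibitem{kpz} M. Kisin, G. Pappas and R. Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, arXiv:2409.03689.

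\bibitem{kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{kottwitz} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem{mm} T. Matsusaka and D. Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. 86 (1964).

\bibitem{ms} Y. Matsushima and G. Shimura, \emph{On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes}, Ann. of Math. 78 (1963).

\bibitem{mok} N. Mok, \emph{The holomorphic or anti-holomorphic character of harmonic maps into irreducible compact quotients of polydiscs}, Math. Ann. 272 (1985).

\bibitem{ns} J. Nekov\'a\v{r} and A. J. Scholl, \emph{Introduction to plectic cohomology}, Contemp. Math. 664 (2016).

\bibitem{pappas} G. Pappas, \emph{On integral models of Shimura varieties}, arXiv:2003.13040.

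\bibitem{pr} G. Pappas and M. Rapoport, \emph{Local models in the ramified case, II. Splitting models}, Duke Math. J. 127 (2005).

\bibitem{ribet} K. Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. 98 (1976).

\bibitem{st} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968).

\bibitem{simpson} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem{tx} Y. Tian and L. Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compos. Math. 152 (2016).

\bibitem{voight} J. Voight, \emph{Quaternion algebras}, Graduate Texts in Mathematics 288, Springer, 2021.

\bibitem{xz} L. Xiao and X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

\end{thebibliography}

\end{document}
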